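\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\frac12}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\HH}{\mathcal H}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\title[Universal growth and decay for the half-wave equation]
{Universal Sobolev Growth and Decay for the Defocusing Cubic Half-Wave
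Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the potential energy of every finite-energy solution of the
defocusing cubic half-wave equation on the line tends to zero, although free
waves do not decay. We deduce that every nonzero solution satisfies
$\||D|^su(t)\|_{L^r}\to\infty$ for all $1<r<2$ and $s>1/r$. No smallness,
symmetry or genericity is assumed. For Schwartz data the divergence is at
least a power of $\log t$ at all large times, and the inhomogeneous norms
grow polynomially along a sequence of times. At the endpoint $r=2$ we show
that an orbit can stay bounded in $H^s$, $s>\half$, only if it tends to zero
uniformly and its energy drifts away from the light cone.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Bourgain asked whether a defocusing Hamiltonian equation can have orbits
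which are unbounded in a Sobolev norm not controlled by its conservation laws
\cite{Bourgain}. Positive answers usually come from special data. This is
the case in the work of Hani on resonant periodic models \cite{Hani}, of
Hani--Pausader--Tzvetkov--Visciglia on product spaces \cite{HPTV}, and of Xu
on the half-wave Schr\"odinger equation \cite{Xu}. For the cubic Szeg\H{o}
equation, unbounded orbits are generic on the circle
\cite{GerardGrellierHankel} and on the line \cite{GerardPushnitski}, but they
coexist with solitons and many other bounded orbits \cite{PocovnicuExplicit}.

The Szeg\H{o} equation approximates the cubic half-wave equation on long
finite intervals, which yields finite amplification of Sobolev norms
\cite{GerardGrellierEffective,PocovnicuApprox}. A focusing two-soliton with
transient growth was constructed in \cite{GLPR}. Chen \cite{ChenLine}
recently obtained infinite cascades on the line by gluing such solutions at
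larger and larger distances. In the defocusing case his theorem gives
logarithmic growth in $H^s$, $s>\half$, along a sequence of times, for a dense
$G_\delta$ set of data in $H^\infty(\R)$. Each new burst is carried by a new
distant packet, and he points out that the method does not reach Schwartz
data. On the circle he has constructed solutions with exponential growth for
$\half<s<\frac32$ \cite{ChenTorus}.

These results do not describe the long-time behavior of a given solution on
the line. To our knowledge, it was not even known whether the defocusing
equation has breathers. For the local defocusing wave equation in one
dimension, Lindblad and Tao proved that finite-energy solutions decay on
average \cite{LindbladTao}, and Wei and Yang removed the time average
\cite{WeiYang}; see also \cite{Shen}. Those arguments use positive energy
fluxes through light rays. The half-wave equation has no finite speed of
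propagation, and Szeg\H{o} solitons, read in its variables, travel faster
than light.

We study
\begin{equation}\label{eq:hw}
 i\partial_tu-|D|u=|u|^2u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R.
\end{equation}
Here $D=-i\partial_x$ and
$\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\dd x$. We write
$\norm f_r=\norm f_{L^r(\R)}$, $\ip fg=\int f\overline g$, and $f_\pm$ for the
parts of $f$ with positive and negative frequencies. For $f\in L^2$, the
quantity $\norm{|D|^sf}_r$ is $+\infty$ if $|D|^sf\notin L^r$, and
$\norm f_{W^{s,r}}:=\norm f_r+\norm{|D|^sf}_r$.

We use the following well-posedness statement; see
\cite{GerardGrellierEffective,PocovnicuApprox,KLR}. For $s\geq\half$ and
$u_0\in H^s$, equation \eqref{eq:hw} has a unique solution
$u\in C(\R;H^s)$. For each $t$ the map $u_0\mapsto u(t)$ is continuous on
$H^{1/2}$. The quantities
\[
 M=\norm u_2^2,\qquad
 E=\norm u_{\dot H^{1/2}}^2+\tfrac12\norm u_4^4,\qquad
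 P=\norm{u_+}_{\dot H^{1/2}}^2-\norm{u_-}_{\dot H^{1/2}}^2
\]
are conserved. The free flow is
\begin{equation}\label{eq:free}
 e^{-it|D|}f=f_+(\cdot-t)+f_-(\cdot+t).
\end{equation}
It does not decay, and it is bounded on $W^{s,r}$, $1<r<\infty$, uniformly in
time. If $u_0$ is Schwartz, then $u(t)\in W^{s,r}$ for all $t$, all $s\geq0$
and all $1<r<\infty$. To see this, regard \eqref{eq:hw} as a linear equation
with the smooth potential $|u|^2$ and iterate Duhamel's formula in
$W^{k,r}\cap L^2$ for integers $k$.

\subsection{Results and ideas}

Our first theorem shows that, in every space $W^{s,r}$ with $1<r<2$ which
embeds in $L^\infty$, the only bounded orbit is zero. Write
\begin{equation}\label{eq:exponents}
 \gamma:=\frac1r-\half,\qquad
 \kappa:=\min\Bigl\{\frac1r-\half,\ s-\frac1r\Bigr\}.
\end{equation}

\begin{theorem}[Universal growth]\label{thm:growth}
Let $1<r<2$, $s>1/r$, and $u_0\in H^{1/2}(\R)\setminus\{0\}$. Then
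\begin{equation}\label{eq:limit}
 \lim_{t\to\infty}\norm{|D|^su(t)}_r=+\infty.
\end{equation}
If $u_0$ is Schwartz, then for all sufficiently large $t$,
\begin{equation}\label{eq:log-growth}
 \norm{|D|^su(t)}_r\geq c\,(\log t)^{\kappa/2}.
\end{equation}
Moreover, for every $u_0\in H^{1/2}\setminus\{0\}$ and every $T\geq1$,
\begin{equation}\label{eq:poly-growth}
 \sup_{0\leq t\leq T}\norm{u(t)}_{W^{s,r}}
 \geq\sup_{0\leq t\leq T}\norm{u(t)}_r
 \geq c\,T^{\gamma^2/(1+3\gamma)}.
\end{equation}
The constant $c>0$ depends on $u_0$, $r$ and $s$.
\end{theorem}

For example, $\norm{\partial_xu(t)}_r\to\infty$ for every $1<r<2$ and every
nonzero $u_0\in C_c^\infty(\R)$. The source of the growth is a nonlinear
decay estimate. Put
\begin{equation}\label{eq:densities}
 e_\pm:=\bigl||D|^{1/2}u_\pm\bigr|^2,\qquad
 q:=\tfrac12|u|^4,\qquad e:=e_++e_-+q,
\end{equation}
so that $\int e\dd x=E$, and let
$E_{\rm ext}(R):=\int_{|x|\geq R}e(0,x)\dd x$.

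\begin{theorem}[Decay of all finite-energy solutions]\label{thm:decay}
Let $\norm{u_0}_{H^{1/2}}\leq\Lambda$. For all $t_0\in\R$ and $t,T\geq2$,
\begin{align}
 \frac1T\int_{t_0}^{t_0+T}\norm{u(\tau)}_4^8\dd\tau
 &\leq\frac{C_\Lambda}{\log T},\label{eq:average}\\
 \norm{u(t)}_4^4
 &\leq C_\Lambda\Bigl(\frac1{\sqrt{\log t}}+E_{\rm ext}(t/2)\Bigr).
 \label{eq:pointwise}
\end{align}
In particular, $\norm{u(t)}_b\to0$ as $t\to\infty$ for every $2<b<\infty$.
The energy splits into two parts with asymptotic velocities $\pm1$: for every
$\eps>0$,
\begin{equation}\label{eq:velocity}
 \int_{|x\mp t|\geq\eps t}e_\pm(t,x)\dd x\longrightarrow0,
 \qquad
 \int_\R e_\pm(t,x)\dd x\longrightarrow\frac{E\pm P}2.
\end{equation}
\end{theorem}

Thus \eqref{eq:hw} has no breathers, standing or moving, and no nonzero
solution scatters; see Remark~\ref{rem:rigidity}.

We do not prove \eqref{eq:limit} for $r=2$, and we leave open whether
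Schwartz data can be unbounded in $H^s$. For $r<2$ the norms in
Theorem~\ref{thm:growth} detect two effects: transfer of energy to high
frequencies, and spreading over a growing region of space. The norm of $H^s$
detects only the first. Theorem~\ref{thm:growth} therefore does not contain
the results of \cite{ChenLine}. At the endpoint we prove the following.

\begin{theorem}[The endpoint $r=2$]\label{thm:endpoint}
Let $s>\half$, $u_0\in H^s(\R)\setminus\{0\}$, and
$A(T):=\sup_{0\leq t\leq T}\norm{u(t)}_{H^s}$. Then
\begin{equation}\label{eq:sup}
 \norm{u(t)}_\infty^{4s-1}=o\bigl(\norm{u(t)}_{H^s}\bigr)
 \qquad(t\to\infty).
\end{equation}
Furthermore, whenever $1\leq L\leq\half\sqrt T$,
\begin{equation}\label{eq:cone}
 \frac1T\int_0^T\int_{||x|-t|\leq L}\bigl||D|^{1/2}u\bigr|^2\dd x\dd t
 \leq C\,A(T)^{1/s}\Bigl(\frac{L^2}T\Bigr)^{\frac{2s-1}{8s}}
 +\frac C{\sqrt T},
\end{equation}
where $C$ depends only on $s$ and $\norm{u_0}_{H^{1/2}}$.
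\end{theorem}

Hence a solution which does not tend to zero uniformly is unbounded in $H^s$.
A solution which keeps, on average, a fixed part of its energy within
distance $t^\theta$ of the light cone, where $0\leq\theta<\half$, has
$A(T)\geq cT^{(1-2\theta)(2s-1)/8}$ for large $T$.

The proof starts from two formal virial identities,
\[
 \ddt\int x\operatorname{Re}(\overline uDu)
 =\norm u_{\dot H^{1/2}}^2+\tfrac12\norm u_4^4,
 \qquad
 \ddt\int x|u|^2=\norm{u_+}_2^2-\norm{u_-}_2^2.
\]
By the first, the momentum of a localized structure moves faster than light.
By the second, its mass does not. We measure the resulting separation with a
two-point functional built from the two densities.

The difficulty lies in truncating the weight $x$. Because the symbol $|\xi|$
has a corner, the local mass flux contains a term coupling $u_+$ to $u_-$.
This term has no sign, and its operator norm is unchanged when the weight is
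dilated. We average the weight over $J$ dyadic scales. The coupling is then
dominated by $J^{-1}$ times the kernel of Hilbert's inequality, while the
positive term is not weakened. This gives \eqref{eq:average}. To remove the
time average, we show that the densities of $E\pm P$ are transported at
speeds $\pm1$, up to a flux controlled by the potential energy and a
low-frequency error.

Several ingredients are borrowed. The first virial identity appears in
\cite{KLR}. The second was used by Bellazzini--Georgiev--Lenzmann--Visciglia
to exclude traveling waves of speed at least one \cite{BGLV}. Two-point
Morawetz functionals were introduced for the Schr\"odinger equation in
\cite{CKSTT}, with one-dimensional versions in \cite{CGT,PlanchonVega}. Tao
compared the velocities of two conserved densities for the generalized KdV
equation \cite{Tao}. Weights averaged over many scales were used by Dodson
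and Murphy \cite{DodsonMurphy}. The contribution of this paper is to control
the nonlocal fluxes of \eqref{eq:hw} in this framework, using only the mass
and the energy, and to derive the conclusions above for all solutions.

\subsection{Organization of the paper}
Section~\ref{sec:tools} derives the local conservation laws.
Section~\ref{sec:decay} establishes the interaction estimate and proves
Theorem~\ref{thm:decay}. Theorems~\ref{thm:growth} and~\ref{thm:endpoint} are
proved in Section~\ref{sec:growth}.

\section{Local conservation tools}\label{sec:tools}

From now on $\norm{u_0}_{H^{1/2}}\leq\Lambda$, and the constants in
$\lesssim$ and $O(\cdot)$ may depend on $\Lambda$. By the conservation laws,
$\norm{u(t)}_{H^{1/2}}\lesssim1$ for all $t$. In this section we also assume
$u_0\in H^\infty$, so that $u\in C^1(\R;H^k)$ for every $k$. In addition to
\eqref{eq:densities}, set
\begin{gather*}
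 \rho:=|u|^2,\qquad \rho_\pm:=|u_\pm|^2,\qquad Q(t):=\norm{u(t)}_4^4,\\
 p:=\operatorname{Re}(\overline uDu),\qquad
 h:=\operatorname{Re}(\overline u|D|u)+q.
\end{gather*}
The densities $\rho$, $p$ and $h$ belong to $C^1(\R;L^1)$.

We call a smooth real function $a$ \emph{admissible} if $a^{(j)}\in L^1$ for
every $j\geq1$. Such a function is bounded, and we put
$[a]_j:=\|\widehat{a^{(j)}}\|_1$ for $j=1,2$. For $w\in L^2$ and a
polynomially bounded symbol $m$, define
\begin{align*}
 B_w[m]&:=(2\pi)^{-1/2}\iint\widehat w(\xi-\eta)\,m(\xi,\eta)\,
 \widehat u(\eta)\overline{\widehat u(\xi)}\dd\xi\dd\eta,\\
 \HH_w(u)&:=\iint_{\xi\eta<0}|\widehat w(\xi-\eta)|\,
 |\widehat u(\eta)|\,|\widehat u(\xi)|\dd\xi\dd\eta.
\end{align*}
Young's inequality gives
\begin{equation}\label{eq:young}
 |B_w[m]|\leq M\norm{\widehat w}_1\sup|m|.
\end{equation}
Each quadratic density $d$ above satisfies $\int wd=B_w[m]$, with the
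following symbols:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
 d&\rho&\rho_\pm&e_\pm&p&h-q\\ \hline
 m&1&\mathbf 1_{\pm\xi>0,\,\pm\eta>0}
 &\sqrt{|\xi\eta|}\,\mathbf 1_{\pm\xi>0,\,\pm\eta>0}
 &\frac{\xi+\eta}2&\frac{|\xi|+|\eta|}2
\end{array}
\]

\begin{lemma}[Comparison of densities]\label{lem:compare}
For admissible $a$,
\begin{equation}\label{eq:compare}
 \abs{\int a\,(p-e_++e_-)}+\abs{\int a\,(h-e)}\leq M[a]_1.
\end{equation}
\end{lemma}

\begin{proof}
The symbols of $p-e_++e_-$ and of $h-e$ are bounded by $\half|\xi-\eta|$.
Indeed, for $\xi\eta>0$ both have modulus
$\half(\sqrt{|\xi|}-\sqrt{|\eta|})^2$, and for $\xi\eta<0$ we have
$|\xi|+|\eta|=|\xi-\eta|$. If $a\in C_c^\infty$, each integral in
\eqref{eq:compare} therefore equals $B_{a'}[m]$, with a symbol independent of
$a$ and bounded by $\half$.

These identities extend to admissible $a$. Take $a_n=a\,\beta(\cdot/n)$,
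where $\beta\in C_c^\infty$ is real and equals one near the origin. Then
$a_n\to a$ pointwise and boundedly, and $a_n'\to a'$ in $L^2$. Since
$u\in H^\infty$, the map $w\mapsto B_w[m]$ is continuous on $L^2$, so we may
pass to the limit. Now apply \eqref{eq:young}.
\end{proof}

We also need Calder\'on's commutator theorem \cite{Calderon}: if $a$ is
Lipschitz and $1<b<\infty$, then
\begin{equation}\label{eq:calderon}
 \norm{[|D|,a]f}_b\leq C_b\norm{a'}_\infty\norm f_b.
\end{equation}

\begin{lemma}[Fluxes]\label{lem:flux}
For admissible $a$ independent of time,
\begin{align}
 \ddt\int a\rho&=\int a'(\rho_+-\rho_-)+O\bigl(\HH_{a'}(u)\bigr),
 \label{eq:mass}\\
 \ddt\int ap&=\int a'e+O\bigl([a]_2\bigr),\label{eq:momentum}\\
 \ddt\int ah&=\int a'p+O\bigl(\norm{a'}_\infty Q\bigr).\label{eq:energy}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal C:=i[|D|,a]$, which is symmetric on $H^\infty$, and let
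\[
 \nu(\xi,\eta):=\frac{|\xi|-|\eta|}{\xi-\eta}.
\]
For $f,g\in H^\infty$,
\begin{equation}\label{eq:commutator}
 \ip{\mathcal Cf}g=(2\pi)^{-1/2}\iint\widehat{a'}(\xi-\eta)\,\nu(\xi,\eta)\,
 \widehat f(\eta)\overline{\widehat g(\xi)}\dd\xi\dd\eta.
\end{equation}
This is Plancherel's theorem if $a\in C_c^\infty$, and the general case
follows from the approximation used in Lemma~\ref{lem:compare}. Note that
$|\nu|\leq1$, and that $\nu=\pm1$ when $\pm\xi>0$ and $\pm\eta>0$.

Multiplication by $a$ commutes with the potential $\rho$. Hence
\[
 \ddt\int a\rho=\ip{\mathcal Cu}u=B_{a'}[\nu].
\]
The region $\xi\eta>0$ contributes $\int a'(\rho_+-\rho_-)$, and the rest is
bounded by $\HH_{a'}(u)$. This proves \eqref{eq:mass}.

Next, $\int ap=\ip{\mathcal Au}u$ with $\mathcal A=\half(aD+Da)$. We have
$i[|D|,\mathcal A]=\half(\mathcal CD+D\mathcal C)$ and
$i[\rho,\mathcal A]=-a\,\partial_x\rho$. Therefore
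\[
 \ddt\int ap
 =B_{a'}\Bigl[\nu\,\frac{\xi+\eta}2\Bigr]-\int a\rho\,\partial_x\rho
 =B_{a'}\Bigl[\nu\,\frac{\xi+\eta}2\Bigr]+\int a'q.
\]
The symbol $\nu(\xi+\eta)/2$ differs from that of $e_++e_-$ by at most
$\half|\xi-\eta|$, by the same two cases as in Lemma~\ref{lem:compare}. The
difference of the two forms is thus $B_{a''}[m]$ with $|m|\leq\half$, and
\eqref{eq:young} gives \eqref{eq:momentum}.

Finally, since $|D|u+|u|^2u=i\partial_tu$,
\begin{align*}
 \ddt\int ah
 &=\operatorname{Re}\ip{|D|(au)+a|D|u+2a|u|^2u}{\partial_tu}\\
 &=\operatorname{Re}\ip{[|D|,a]u+2ia\,\partial_tu}{\partial_tu}
 =\operatorname{Re}\ip{\mathcal Cu}{|D|u+|u|^2u}.
\end{align*}
By \eqref{eq:commutator} and the identity $\nu\cdot(|\xi|+|\eta|)=\xi+\eta$,
\[
 \operatorname{Re}\ip{\mathcal Cu}{|D|u}
 =B_{a'}\Bigl[\nu\,\frac{|\xi|+|\eta|}2\Bigr]=\int a'p.
\]
The remaining term is at most $\norm{\mathcal Cu}_4\norm u_4^3$, so
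\eqref{eq:calderon} proves \eqref{eq:energy}.
\end{proof}

\begin{remark}\label{rem:approximation}
Propositions~\ref{prop:interaction} and~\ref{prop:transport} and
Lemma~\ref{lem:cone} below are stated for $u_0\in H^{1/2}$, but it suffices to
prove them for $u_0\in H^\infty$. Indeed, the solutions $u_n$ with data
$\mathbf 1_{[-n,n]}(D)u_0$ obey the same bound $\Lambda$, and $u_n(t)\to u(t)$
in $H^{1/2}$ for each $t$. Those three statements involve only $e_\pm$, $q$
and $\HH_\varphi(u)$ with $\widehat\varphi\in L^1$. These depend continuously
on $u\in H^{1/2}$, the densities being measured in $L^1$, and they are
uniformly bounded along the sequence. Time integrals converge by dominated
convergence.
\end{remark}

\section{Decay of the potential energy}\label{sec:decay}

\subsection{The interaction estimate}

\begin{proposition}[Separation of mass and momentum]\label{prop:interaction}
Let $\varphi\geq0$ be an even Schwartz function such that $\varphi\geq1$ on
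$[-1,1]$ and $\operatorname{supp}\widehat\varphi\subset[-1,1]$. For
$u_0\in H^{1/2}$, $t_0\in\R$ and $T>0$,
\begin{equation}\label{eq:interaction}
 \frac1T\int_{t_0}^{t_0+T}Q(t)^2\dd t
 \lesssim\frac{\norm\varphi_1}T+\|\widehat{\varphi'}\|_1
 +\frac1T\int_{t_0}^{t_0+T}\HH_\varphi(u(t))\dd t.
\end{equation}
The implicit constant does not depend on $\varphi$.
\end{proposition}

\begin{proof}
Let $a(x)=\int_0^x\varphi$ and $\delta=\|\widehat{\varphi'}\|_1$. Define
\[
 I(t):=\iint a(x-y)\,p(t,x)\rho(t,y)\dd x\dd y.
\]
At each time, $a*\rho$ and $a*p$ are admissible, with derivatives
$\varphi*\rho$ and $\varphi*p$. Since $\norm\rho_1=M$,
\[
 \norm{a*\rho}_\infty\leq M\norm\varphi_1,\qquad
 [a*\rho]_1\leq M\norm{\widehat\varphi}_1\lesssim\norm\varphi_1,\qquad
 [a*\rho]_2\leq M\delta.
\]
The middle bound uses the support of $\widehat\varphi$. As
$I=\int(a*\rho)p$, Lemma~\ref{lem:compare} gives
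\begin{equation}\label{eq:I-bound}
 |I(t)|\leq E\norm{a*\rho}_\infty+M[a*\rho]_1\lesssim\norm\varphi_1.
\end{equation}

For $|\zeta|\leq1$ we have
\[
 \sqrt{2\pi}\,|\widehat p(\zeta)|
 =\abs{\int\Bigl(\xi+\frac\zeta2\Bigr)\widehat u(\xi+\zeta)
 \overline{\widehat u(\xi)}\dd\xi}
 \lesssim\norm u_{H^{1/2}}^2\lesssim1.
\]
Thus $|\widehat{\varphi*p}|\lesssim|\widehat\varphi|$, and
$\HH_{\varphi*p}(u)\lesssim\HH_\varphi(u)$. Because $a$ is odd,
\[
 I'=\int(a*\rho)\,\partial_tp-\int(a*p)\,\partial_t\rho.
\]
We apply \eqref{eq:momentum} and \eqref{eq:mass}, with the weights frozen at
the time under consideration, and obtain
\begin{equation}\label{eq:I-first}
 I'=\int(\varphi*\rho)(e_++e_-+q)-\int(\varphi*p)(\rho_+-\rho_-)
 +O\bigl(\delta+\HH_\varphi(u)\bigr).
\end{equation}

Lemma~\ref{lem:compare}, applied to the translates of $\varphi$, shows that
\[
 \norm{\varphi*(p-e_++e_-)}_\infty\leq M\delta.
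\]
The symbol of $\rho-\rho_+-\rho_-$ is $\mathbf 1_{\xi\eta<0}$, so
\[
 \norm{\varphi*(\rho-\rho_+-\rho_-)}_\infty\leq\HH_\varphi(u).
\]
The densities $\rho_\pm$ and $e_\pm$ are bounded in $L^1$. Within the error
in \eqref{eq:I-first}, we may therefore replace $p$ by $e_+-e_-$, and replace
$\rho$ by $\rho_++\rho_-$ in the term paired with $e_++e_-$. Since $\varphi$
is even, the products of densities with equal signs cancel. We are left with
\begin{equation}\label{eq:I-positive}
\begin{split}
 I'={}&\iint\varphi(x-y)
 \bigl[q(x)\rho(y)+2e_+(x)\rho_-(y)+2e_-(x)\rho_+(y)\bigr]\dd x\dd y\\
 &+O\bigl(\delta+\HH_\varphi(u)\bigr).
\end{split}
\end{equation}
All three terms in the bracket are nonnegative.

It remains to bound the first of them from below. For $n\in\mathbb Z$, let
$I_n=[n,n+1]$ and
\[
 m_n=\int_{I_n}|u|^2,\qquad Q_n=\int_{I_n}|u|^4,\qquad
 g_n=m_n+\iint_{I_n\times I_n}\frac{|u(x)-u(y)|^2}{|x-y|^2}\dd x\dd y.
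\]
Then $\sum_ng_n\leq C\norm u_{H^{1/2}}^2\lesssim1$. Extend $u|_{I_n}$ to the
line by reflection and a cutoff, an operation which is bounded on both $L^2$
and $H^{1/2}$. The Gagliardo--Nirenberg inequality
$\norm f_4^4\leq C\norm f_2^2\norm f_{\dot H^{1/2}}^2$ then gives
$Q_n\leq Cm_ng_n$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:coercive}
 Q^2\lesssim\Bigl(\sum_n\sqrt{Q_nm_n}\sqrt{g_n}\Bigr)^2
 \lesssim\sum_nQ_nm_n
 \leq2\iint\varphi(x-y)\,q(x)\rho(y)\dd x\dd y.
\end{equation}
Integrating \eqref{eq:I-positive} in time and using \eqref{eq:I-bound} and
\eqref{eq:coercive} proves \eqref{eq:interaction}.
\end{proof}

\subsection{Transport of energy and proof of Theorem~\ref{thm:decay}}

The next estimate replaces finite speed of propagation.

\begin{proposition}[Approximate transport]\label{prop:transport}
For $u_0\in H^{1/2}$, $t\geq0$, $R\geq1$ and either sign,
\begin{equation}\label{eq:transport}
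 \int_{|x\mp t|\geq R}(2e_\pm+q)(t,x)\dd x
 \lesssim E_{\rm ext}(R/2)+\frac1R+\frac t{R^2}
 +\frac1R\int_0^tQ(\tau)\dd\tau.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\chi=0$ on $[-\half,\half]$, and
$\chi=1$ outside $(-1,1)$. The weights $a_\tau(x)=\chi((x\mp\tau)/R)$ are
admissible, with
\[
 \norm{a_\tau'}_\infty+[a_\tau]_1\lesssim R^{-1},\qquad
 [a_\tau]_2\lesssim R^{-2}.
\]
Set $X(\tau)=\int a_\tau\,(h\pm p)(\tau)$. By \eqref{eq:momentum} and
\eqref{eq:energy},
\begin{align*}
 X'&=\mp\int a_\tau'(h\pm p)+\int a_\tau'p\pm\int a_\tau'e
 +O\bigl(R^{-1}Q+R^{-2}\bigr)\\
 &=\pm\int a_\tau'(e-h)+O\bigl(R^{-1}Q+R^{-2}\bigr).
\end{align*}
Lemma~\ref{lem:compare}, with the weight $a_\tau'$, bounds the last integral
by $O(R^{-2})$. The same lemma, with the weight $a_\tau$, gives
\[
 X(\tau)=\int a_\tau\,(2e_\pm+q)(\tau)+O(R^{-1}).
\]
Integrate $X'$ over $[0,t]$ and use $0\leq2e_\pm+q\leq2e$.
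\end{proof}

We now prove Theorem~\ref{thm:decay}. Fix a function $\psi$ satisfying the
hypotheses of Proposition~\ref{prop:interaction}. One may take a large
multiple of $g^2$, where $\widehat g\not\equiv0$ is smooth, even, nonnegative
and supported in $[-\half,\half]$. For an integer $J\geq1$, the function
\[
 \varphi_J(x):=\frac1J\sum_{j=0}^{J-1}\psi(2^{-j}x)
\]
satisfies the same hypotheses. Moreover,
\[
 \norm{\varphi_J}_1\lesssim2^J,\qquad
 \|\widehat{\varphi_J'}\|_1\lesssim\frac1J\sum_{j\geq0}2^{-j}\lesssim\frac1J,
 \qquad
 |\widehat{\varphi_J}(\zeta)|
 \lesssim\frac1J\sum_{j\geq0:\ 2^j|\zeta|\leq1}2^j
 \lesssim\frac1{J|\zeta|}.
\]
When $\xi\eta<0$ we have $|\xi-\eta|=|\xi|+|\eta|$. Hilbert's inequality
therefore yields
\begin{equation}\label{eq:hilbert}
 \HH_{\varphi_J}(u)\lesssim\frac1J\int_0^\infty\!\!\int_0^\infty
 \frac{|\widehat u(\xi)|\,|\widehat u(-\eta)|}{\xi+\eta}\dd\xi\dd\eta
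 \leq\frac\pi J\norm{u_+}_2\norm{u_-}_2\lesssim\frac1J.
\end{equation}
The right-hand side of \eqref{eq:interaction} is thus $O(2^J/T+1/J)$. The
choice $J=\lceil\half\log_2T\rceil$ proves \eqref{eq:average}.

By \eqref{eq:average} and the Cauchy--Schwarz inequality,
$\int_0^tQ\lesssim t(\log t)^{-1/2}$ for $t\geq2$. Take $R=t$ in
\eqref{eq:transport}. The sets $\{|x-t|\geq t\}$ and $\{|x+t|\geq t\}$ cover
$\R$, and $q$ appears on the left for both signs. Adding the two inequalities
proves \eqref{eq:pointwise}. Since $e(0)\in L^1$, it follows that $Q(t)\to0$.

The choice $R=\eps t$ gives the first limit in \eqref{eq:velocity}. The second
follows from $2\int e_\pm=E\pm P-\half Q$.

Finally, for $2<b<\infty$,
\begin{equation}\label{eq:Lb}
 \norm{u(t)}_b\lesssim_bQ(t)^{\min\{1/2-1/b,\ 1/b\}}.
\end{equation}
For $b\leq4$ this is H\"older's inequality between $L^2$ and $L^4$. For $b>4$,
we split at a frequency $N>0$ and use Bernstein's inequality to get
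\[
 \norm u_b\lesssim_bN^{1/4-1/b}Q^{1/4}+N^{-1/b}\norm u_{\dot H^{1/2}}.
\]
If $u\neq0$, take $N=Q^{-1}$. This completes the proof of
Theorem~\ref{thm:decay}.

\begin{remark}\label{rem:rigidity}
For every $f\in L^2$,
\[
 \sup_{y\in\R}\int|u(t,x)|\,|f(x-y)|\dd x\longrightarrow0.
\]
This follows from H\"older's inequality if $f\in L^{4/3}$, and in general by
density and conservation of mass. In particular, no nonzero forward orbit is
precompact in $L^2$ modulo translations. By \eqref{eq:free}, $|u(t)|$ is also
asymptotically orthogonal to $|e^{-it|D|}f|$. Hence no nonzero solution
approaches a free wave in $L^2$, even after multiplication by an arbitrary
phase $e^{i\theta(t,x)}$.
\end{remark}

\section{Growth of Sobolev norms}\label{sec:growth}

\subsection{Interpolation and proof of Theorem~\ref{thm:growth}}

In this subsection the constants may depend on $u_0$, $r$ and $s$. Put
\[
 \vartheta:=\frac1{2s},\qquad b:=\frac{2s-1}{s-1/r}.
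\]
The assumptions $r<2$ and $s>1/r$ give $0<\vartheta<1$ and $2<b<\infty$. Also,
\[
 \frac{2\vartheta}r+\frac{2(1-\vartheta)}b=1.
\]
Let $u_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley pieces of $u(t)$.
Pointwise in $x$,
\[
 \sum_NN|u_N|^2\leq\Bigl(\sum_NN^{2s}|u_N|^2\Bigr)^\vartheta
 \Bigl(\sum_N|u_N|^2\Bigr)^{1-\vartheta}.
\]
We integrate, and apply H\"older's inequality and the square function
estimates in $L^r$ and $L^b$. This gives
\[
 \norm{u(t)}_{\dot H^{1/2}}^{2s}
 \lesssim\norm{|D|^su(t)}_r\norm{u(t)}_b^{2s-1}.
\]
Since $(2s-1)/b=s-1/r$ and $(2s-1)(\half-\frac1b)=\gamma$, estimate
\eqref{eq:Lb} yields $\norm{u(t)}_b^{2s-1}\lesssim Q(t)^\kappa$. Moreover,
$\norm{u(t)}_{\dot H^{1/2}}^2=E-\half Q(t)\to E>0$. Consequently, for all
large $t$,
\begin{equation}\label{eq:growth-Q}
 \norm{|D|^su(t)}_r\gtrsim Q(t)^{-\kappa}.
\end{equation}
This proves \eqref{eq:limit}.

If $u_0$ is Schwartz, the functions
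$\mathbf 1_{\pm\xi>0}|\xi|^{1/2}\widehat{u_0}(\xi)$ belong to $W^{1,1}(\R)$.
Thus $e(0,x)\lesssim|x|^{-2}$ and $E_{\rm ext}(R)\lesssim R^{-1}$. Estimate
\eqref{eq:pointwise} becomes $Q(t)\lesssim(\log t)^{-1/2}$, and
\eqref{eq:growth-Q} gives \eqref{eq:log-growth}.

For \eqref{eq:poly-growth} we use Proposition~\ref{prop:interaction} at a
single scale. H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \norm{u(t)}_2^{1+4\gamma}\leq\norm{u(t)}_r\,Q(t)^\gamma.
\end{equation}
Since $Q\leq2E$, we have $\norm{u(t)}_r\gtrsim1$. It is therefore enough to
bound from below
\[
 S:=\max\Bigl\{1,\ \sup_{0\leq t\leq T}\norm{u(t)}_r\Bigr\},
\]
which we may assume finite. By \eqref{eq:holder}, $Q\gtrsim S^{-1/\gamma}$ on
$[0,T]$.

Take $\varphi=\psi(\cdot/R)$ with $R\geq1$. The integrand of $\HH_\varphi(u)$
is supported where $|\xi|+|\eta|\leq R^{-1}$. The inequalities of H\"older and
Hausdorff--Young give, on $[0,T]$,
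\[
 \HH_\varphi(u)\lesssim R\Bigl(\int_{|\xi|\leq1/R}|\widehat u|\dd\xi\Bigr)^2
 \lesssim R^{1-2/r}\norm u_r^2\leq R^{-2\gamma}S^2.
\]
Also $\|\widehat{\varphi'}\|_1\lesssim R^{-1}\leq R^{-2\gamma}S^2$. Hence
\eqref{eq:interaction} implies
\[
 S^{-2/\gamma}\lesssim\frac RT+R^{-2\gamma}S^2.
\]
With $R=(TS^2)^{1/(1+2\gamma)}\geq1$, this reads
\[
 S^{-2/\gamma}\lesssim S^{2/(1+2\gamma)}\,T^{-2\gamma/(1+2\gamma)},
\]
that is, $S\gtrsim T^{\gamma^2/(1+3\gamma)}$. Theorem~\ref{thm:growth} is
proved.

\subsection{The light cone and proof of Theorem~\ref{thm:endpoint}}

Near the light cone, the momentum identity alone gives polynomial decay.

\begin{lemma}[Decay near the light cone]\label{lem:cone}
For $u_0\in H^{1/2}$ and $T\geq1$,
\begin{equation}\label{eq:cone-decay}
 \int_0^T\int_{||x|-t|\leq\sqrt T}|u|^4\dd x\dd t\lesssim\sqrt T.
\end{equation}
\end{lemma}

\begin{proof}
Let $R=\sqrt T$ and $a(x)=\int_0^x\psi(y/R)\dd y$. Then
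$\norm a_\infty\lesssim R$, $[a]_1\lesssim1$ and $[a]_2\lesssim R^{-1}$. Set
$Y(t)=\int a(x\mp t)\,p(t,x)\dd x$. Lemma~\ref{lem:compare} gives
$|Y|\lesssim R$. By \eqref{eq:momentum} and the same lemma,
\[
 Y'=\int a'(x\mp t)(e\mp p)\dd x+O(R^{-1})
 =\int\psi\Bigl(\frac{x\mp t}R\Bigr)(2e_\mp+q)\dd x+O(R^{-1}).
\]
Integrate over $[0,T]$ and add the results for the two signs.
\end{proof}

We turn to Theorem~\ref{thm:endpoint}, and allow the constants to depend on
$s$. For every $N>0$, Bernstein's inequality gives
\[
 \norm u_\infty\lesssim N^{1/4}Q^{1/4}+N^{1/2-s}\norm u_{H^s}.
\]
Choosing $N$ so that the two terms are equal, we obtain
$\norm u_\infty^{4s-1}\lesssim Q^{s-1/2}\norm u_{H^s}$. Since $Q(t)\to0$, this
proves \eqref{eq:sup}.

For \eqref{eq:cone}, let $\beta\in C_c^\infty$ equal one on $[-1,1]$, and let
$K_N$ be the convolution kernel of $|D|^{1/2}\beta(D/N)$. A dyadic
decomposition of the symbol near the origin gives
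$|K_1(x)|\lesssim(1+|x|)^{-3/2}$. Since $K_N(x)=N^{3/2}K_1(Nx)$,
\[
 \norm{K_N}_1\lesssim N^{1/2},\qquad |K_N(x)|\lesssim|x|^{-3/2},
\]
uniformly in $N>0$. For $0\leq t\leq T$, put
\[
 \omega_t=\{x:||x|-t|\leq L\},\qquad
 \Omega_t=\{x:||x|-t|\leq\sqrt T\}.
\]
The set $\omega_t$ has measure at most $4L$, and its distance from
$\R\setminus\Omega_t$ is at least $\half\sqrt T$. Decompose
\[
 |D|^{1/2}u=K_N*(\mathbf 1_{\Omega_t}u)
 +K_N*(\mathbf 1_{\R\setminus\Omega_t}u)
 +|D|^{1/2}\bigl(1-\beta(D/N)\bigr)u.
\]
We estimate the three terms in $L^2(\omega_t)$. By the inequalities of
H\"older and Young, the first is $O(L^{1/4}N^{1/2}\norm u_{L^4(\Omega_t)})$.
The second involves only the part of $K_N$ on $|x|\geq\half\sqrt T$, whose
$L^1$ norm is $O(T^{-1/4})$. The third is $O(N^{1/2-s}A(T))$ by Plancherel's
theorem. Therefore
\[
 \int_{\omega_t}\bigl||D|^{1/2}u\bigr|^2\dd x
 \lesssim NL^{1/2}\norm{u(t)}_{L^4(\Omega_t)}^2+T^{-1/2}+N^{1-2s}A(T)^2.
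\]
By Lemma~\ref{lem:cone} and the Cauchy--Schwarz inequality, the average of
$\norm{u(t)}_{L^4(\Omega_t)}^2$ over $[0,T]$ is $O(T^{-1/4})$. With
$\sigma=(L^2/T)^{1/4}$, the left-hand side of \eqref{eq:cone} is thus at most
a constant times
\[
 N\sigma+N^{1-2s}A(T)^2+T^{-1/2}.
\]
The choice $N=(A(T)^2/\sigma)^{1/(2s)}$ proves \eqref{eq:cone}.

\end{document}
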